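# Every finite heart of an acyclic Calabi–Yau Ginzburg algebra is reachable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be an acyclic quiver and $N\ge3$. King and Qiu proved that the graph of *reachable* hearts of the Calabi–Yau-$N$ Ginzburg algebra of $Q$, modulo spherical twists, is the higher cluster exchange graph. We remove the reachability hypothesis for every $Q$, tame and wild types included. The graph of *all* finite hearts is connected, the Artin group of $Q$ acts freely on it, and the quotient is the cluster exchange graph. We also classify the spherical objects for every $Q$ and every $N\ge2$.

## 1. Introduction

Let $k$ be an algebraically closed field, $Q$ a finite acyclic quiver with vertex set $I$, and $N\ge2$. Let $\Gamma=\Gamma_NQ$ be the Ginzburg dg algebra and $\mathcal D=\mathcal D_N(Q)$ its finite-dimensional derived category. This category is $N$-Calabi–Yau and is generated by the simples $S_i$ of its standard heart $\mathcal A$.

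An object $X$ is *spherical* if $\operatorname{Hom}^\bullet(X,X)=k\oplus k[-N]$. The $S_i$ are spherical, and their twists $T_i$ generate the Seidel–Thomas group $\mathrm{Br}$. The *Artin group* $B_Q$ has generators $\sigma_i$, $i\in I$. Two generators commute if no arrow joins their vertices, satisfy the braid relation if exactly one does, and satisfy no relation otherwise. There is a surjection $B_Q\to\mathrm{Br}$, $\sigma_i\mapsto T_i$ [ST].

The heart of a bounded t-structure is *finite* if it is a length category with finitely many simples. Let $\mathrm{EG}^{\rm fin}$ be the oriented graph of all finite hearts of $\mathcal D$, with simple forward tilts as edges. Let $\mathrm{EG}^\circ$ be the component of $\mathcal A$; its vertices are the *reachable* hearts. For $N\ge3$, the main theorem of King and Qiu [KQ] is
$$\mathrm{EG}^\circ/\mathrm{Br}\cong\mathrm{CEG}_{N-1}(Q),$$
where the right side is the exchange graph of cluster tilting objects in the $(N-1)$-cluster category. This leaves open whether there are other finite hearts, and does not identify $\mathrm{Br}$.

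**Theorem A.** *Let $Q$ be any acyclic quiver and $N\ge3$.*

1. *Every finite heart of $\mathcal D_N(Q)$ is reachable.*
2. *The Artin group $B_Q$ acts freely on the finite hearts, and*
$$\mathrm{EG}^{\rm fin}/B_Q\cong\mathrm{CEG}_{N-1}(Q).$$

**Theorem B.** *Let $Q$ be any acyclic quiver and $N\ge2$. Every spherical object of $\mathcal D_N(Q)$ is isomorphic to $\beta S_i[m]$ for some $\beta\in B_Q$, $i\in I$ and $m\in\mathbb Z$.*

In particular, for $N\ge3$ any two silting objects of $\operatorname{per}\Gamma$ are connected by irreducible mutations (Corollary 7.4).

### Previous results

For $N=3$, Keller and Nicolás proved the statement about reachable hearts for quivers with potential; see [K2]. Hanihara and Iyama [HI] study which other Calabi–Yau dg algebras have their cluster tilting objects parametrised by silting objects in a fundamental domain.

For Dynkin quivers, Theorem A is known. Freeness is due to Qiu and Woolf [QW], after the faithfulness theorems of [ST, BT]. Reachability follows from the silting-discreteness theorem of Adachi, Mizuno and Yang [AMY], which relies on finiteness properties that fail outside Dynkin type. Mizuno and Yang [MY] prove the Dynkin analogue for $N=2$.

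For $N=2$, Theorem B is known in Dynkin type [BDL, HW] and in affine type $A$ [IU, IUU].

Two recent preprints of OpenAI [O1, O2] introduce *harmonic heights* for an Artin group acting on complexes over a framed zigzag algebra. They prove the $K(\pi,1)$ and parabolic intersection conjectures. In particular, [O2] determines the stabiliser of a frame object for every Artin group.

### What is new

The new results are Theorem A(1) and Theorem B for arbitrary $Q$. To my knowledge, neither was known for general affine or wild quivers. They concern hearts and objects that are not assumed to come from the group action.

We deduce Theorem A from a statement about single objects. Form $\widetilde Q$ by adding a vertex $o$, joined to every $i\in I$ by one arrow. Orient all these arrows alike, so that $\operatorname{Hom}^\bullet(S_i,S_o)=k[-1]$. Call $X\in\mathcal D_N(\widetilde Q)$ *framed* if $S_o$ occurs once as a composition factor of $H^0X$ and does not occur in any other $H^jX$.

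**Theorem C.** *For $N\ge2$, the group $B_Q$ acts simply transitively on the isomorphism classes of framed spherical objects of $\mathcal D_N(\widetilde Q)$.*

In Section 7 we attach a framed spherical object to every finite heart. When this object is $S_o$, the heart lies in King and Qiu's fundamental domain.

The harmonic heights and the estimates of Section 3 are adapted from [O1]. Our contribution there is to apply them to an arbitrary spherical object within a fixed range of cohomological degrees. The freeness half of Theorem C is the analogue of the stabiliser theorem of [O2], and I do not claim it as essentially new. Section 5 proves it because our signs, gradings and ground field differ. No result of [O1, O2] is assumed.

## 2. Notation and models

Write $\operatorname{Hom}^p(X,Y)=\operatorname{Hom}(X,Y[p])$, and $\hom^p$ for its dimension. The symbols $H^j$, $\tau_{\ge0}$, $\mathcal D^{\le b}$, $\mathcal D^{[a,b]}$ refer to the standard t-structure, indexed cohomologically. For $M\in\mathcal A$, let $[M]$ be its vector of composition multiplicities. Put $\alpha_i=[S_i]$ and $|x|=\sum_i x_i$.

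Let $A=A_N$ be the graded algebra with basis consisting of:

- orthogonal idempotents $e_i$, of degree $0$;
- elements $a\in e_iAe_j$ and $a^*\in e_jAe_i$, of degrees $1$ and $N-1$, for each arrow $a$ of $Q$;
- elements $\omega_i\in e_iAe_i$, of degree $N$.

The products are $aa^*=\omega_i$ and $a^*a=(-1)^{N-1}\omega_j$. All other products of basis elements of positive degree vanish.

The Ginzburg algebra is the Koszul dual of $A$; see [K1, HLW]. Thus $\mathcal D$ is the homotopy category of *twisted complexes* over $A$, with $S_i=e_iA$. These are the right dg modules $X=\bigoplus_{p=1}^r x_pA$ in which each $x_pA$ is a shift of some $e_iA$ and $dx_p\in\sum_{q<p}x_qA$. The twists are
$$T_iX=\operatorname{Cone}\bigl(\operatorname{Hom}^\bullet(S_i,X)\otimes S_i\to X\bigr).$$

Build an object from the composition factors of its cohomology, in order of increasing degree. This gives a *minimal* twisted complex, meaning that $dX\subset XA^{>0}$. Therefore
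$$m_i(X):=\sum_j[H^jX]_i=\dim H^\bullet(X/XA^{>0})e_i,\tag{2.1}$$
where the right side may be computed from any twisted complex representing $X$.

For a set $J$ of vertices, let $\mathcal A_J$ and $\mathcal D_J$ be the Serre and triangulated subcategories generated by the $S_s$, $s\in J$. Let $B_J$ be the subgroup generated by the $\sigma_s$, $s\in J$. The category $\mathcal D_J$ is the category of the full subquiver on $J$, compatibly with twists, so we may freely adjoin vertices to a quiver. The twist triangle gives
$$[H^j(\beta X)]_i=[H^jX]_i\qquad(\beta\in B_J,\ i\notin J).\tag{2.2}$$

## 3. Descent in Calabi–Yau dimension two

In Sections 3–5 we take $N=2$. In this section the acyclic quiver is arbitrary, with vertex set $V$.

The Euler form is symmetric. We have $(\alpha_i,\alpha_i)=2$, and for $i\ne j$ the number $-(\alpha_i,\alpha_j)$ counts the arrows between $i$ and $j$. Inside the form we write $M$ for $[M]$. For $M,Z\in\mathcal A$, the space $\operatorname{Hom}^p(M,Z)$ vanishes unless $0\le p\le2$, and
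$$\hom^1(M,Z)=\hom(M,Z)+\hom(Z,M)-(M,Z).\tag{3.1}$$

The spectral sequence
$$E_2^{p,q}=\bigoplus_i\operatorname{Hom}^p(H^iX,H^{i+q}Y)\Longrightarrow\operatorname{Hom}^{p+q}(X,Y)\tag{3.2}$$
has three columns, so its middle column survives. In particular,
$$\hom^{q+1}(X,Y)\ge\hom^1(H^0X,H^qY).\tag{3.3}$$

The following observation is as in [IU].

**Lemma 3.1.** *If $X$ is spherical, then $\operatorname{Hom}^1(H^iX,H^jX)=0$ for all $i,j$. Hence $(M,M)\ge2$ for every nonzero cohomology object $M$ of $X$.*

*Proof.* Take $Y=X$ in (3.2). Then $E_2^{1,q}=0$ for $q\ne\pm1$. The identity spans $\operatorname{Hom}(X,X)$ and is nonzero in $E_\infty^{0,0}$, so $E_2^{1,-1}=0$. Since (3.1) is symmetric, $E_2^{1,1}=0$ too. The last assertion follows from (3.1). ∎

### Twists

Call $J\subset V$ *Dynkin* if the form is positive definite on $\mathbb R^J$. Such a set may be empty or disconnected. Its Weyl group $W_J$ is finite. For $w\in W_J$, let $T_w$ be the product of twists along a reduced word. It acts on classes as $w$.

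**Lemma 3.2.**

1. *The functor $T_s$ preserves $\mathcal D^{\ge0}$, and $T_s^{-1}$ preserves $\mathcal D^{\le0}$. For $X\in\mathcal D^{\le0}$, we have $T_sX\in\mathcal D^{\le0}$ if and only if $\operatorname{Hom}(X,S_s)=0$.*
2. *Let $J$ be Dynkin, $w\in W_J$ and $M\in\mathcal A$. There is a subobject $U\subset M$ with*
$$U\in\mathcal A_J,\qquad T_w^{-1}U\in\mathcal A[1],\qquad T_w^{-1}(M/U)\in\mathcal A.$$
*If $w$ is the longest element and $M\in\mathcal A_J$, then $U=M$.*

*Proof.* (1) We have $T_sS_s=S_s[-1]$ and $T_sS_t\in\mathcal A$ for $t\ne s$. So $T_s\mathcal A\subset\mathcal D^{[0,1]}$, which gives the first assertion. If $X\in\mathcal D^{\le0}$, then $T_sX\in\mathcal D^{\le1}$ and $H^1T_sX\in\mathcal A_{\{s\}}$. The second assertion follows from
$$\operatorname{Hom}(H^1T_sX,S_s)=\operatorname{Hom}(T_sX,S_s[-1])=\operatorname{Hom}(X,S_s).$$

(2) We show by induction on length that $T_w\mathcal A\subset\mathcal D^{[0,1]}$. This inclusion says that $T_w\mathcal A$ is a Happel–Reiten–Smalø tilt of $\mathcal A$. Its simple object $T_wS_s$ therefore lies in $\mathcal A$ or in $\mathcal A[-1]$. If $\ell(ws)>\ell(w)$, then $w\alpha_s>0$, so it lies in $\mathcal A$. Hence $T_{ws}S_s\in\mathcal A[-1]$, while $T_{ws}S_t\in T_w\mathcal A$ for $t\ne s$. This completes the induction.

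Take $U$ to be the torsion part of $M$ for this tilt. It lies in $\mathcal A_J$ by (2.2). In the last case, $w^{-1}[M/U]$ is both nonnegative and nonpositive, so $M/U=0$. ∎

Call $Z\in\mathcal A$ *$J$-free* if $\operatorname{Hom}(S_s,Z)=0$ for all $s\in J$. Call $Z\in\mathcal D$ *$J$-orthogonal* if $\operatorname{Hom}^\bullet(S_s,Z)=0$ for all $s\in J$. The group $B_J$ fixes every $J$-orthogonal object. For the next lemma, compare [HW, O1].

**Lemma 3.3.** *Let $J$ be Dynkin and $X\in\mathcal D^{\le0}$. Suppose that $H^iY$ is $J$-orthogonal for all $i<0$. Suppose also that every composite $\beta X\to S_s\to\beta Y$, with $\beta\in B_J$ and $s\in J$, is zero. Then there is $\beta\in B_J$ such that $\beta X\in\mathcal D^{\le0}$, $\tau_{<0}\beta Y\cong\tau_{<0}Y$, and $H^0\beta Y$ is $J$-free.*

*Proof.* Choose $w\in W_J$ of maximal length with $T_wX\in\mathcal D^{\le0}$. The functor $T_w$ fixes $\tau_{<0}Y$ and preserves $\mathcal D^{\ge0}$. Thus
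$$\tau_{<0}T_wY\cong\tau_{<0}Y,\qquad\tau_{\ge0}T_wY\cong T_w\tau_{\ge0}Y.$$

Suppose $S_s$ embeds in $H^0T_wY$ for some $s\in J$. Since $\tau_{<0}Y$ is $J$-orthogonal, the embedding lifts to a map $S_s\to T_wY$. Its composite with any nonzero map $T_wX\to S_s$ would be nonzero on $H^0$. So $\operatorname{Hom}(T_wX,S_s)=0$, and $T_sT_wX\in\mathcal D^{\le0}$.

Also $\operatorname{Hom}(T_w^{-1}S_s,\tau_{\ge0}Y)\ne0$, so $T_w^{-1}S_s\notin\mathcal A[1]$. By Lemma 3.2(2), it lies in $\mathcal A$. Hence $w^{-1}\alpha_s>0$ and $\ell(sw)>\ell(w)$, contradicting maximality. ∎

### Harmonic extension

For $J$ Dynkin and $x\in\mathbb N^V$, let $h_J(x)\in\mathbb Q^V$ be the unique vector that agrees with $x$ outside $J$ and is orthogonal to every $\alpha_s$, $s\in J$. It depends only on the coordinates of $x$ outside $J$. Define the *complexity*
$$c_J(x)=\bigl(|h_J(x)|,\ \#J\bigr),$$
ordered lexicographically.

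**Lemma 3.4.** *Put $h=h_J(x)$.*

1. *If $y\ge0$ outside $J$ and $(y,\alpha_s)\ge0$ for all $s\in J$, then $y\ge0$. In particular $h\ge0$, and the set of complexities is well ordered.*
2. *If $K\supsetneq J$ and $(h,\alpha_s)>0$ for all $s\in K\setminus J$, then $K$ is Dynkin and $|h_K(x)|<|h|$. If $s\notin J$, the set $J\cup\{s\}$ is Dynkin and $(h,\alpha_s)\le0$, then $c_{J\cup\{s\}}(x)>c_J(x)$.*
3. *For $s\in J$, we have $c_{J\setminus\{s\}}(x)<c_J(x)$ if and only if $x_s\le h_s$.*

*Proof.* The inverse of a Dynkin Cartan matrix has nonnegative entries, and the vectors $h_J(x)$ have bounded denominators. This gives (1).

For (2), let $K'$ be a component of $K$ not contained in $J$, and let $y$ be the restriction of $h$ to $K'$. Then $(y,\alpha_s)\ge0$ on $K'$, with at least one strict inequality. By Perron–Frobenius, the least eigenvalue $\lambda$ of the Cartan matrix of $K'$ has a strictly positive eigenvector $v$. Since $\lambda\sum v_sy_s=(v,y)>0$, we get $\lambda>0$. So $K$ is Dynkin.

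The remaining assertions follow by applying (1) to the difference of the two harmonic extensions. ∎

**Lemma 3.5.** *Let $J$ be Dynkin, $M\in\mathcal A$ and $h=h_J[M]$. Assume that*
$$[H^0T_w^{-1}M]_s>h_s\qquad\text{for all }w\in W_J,\ s\in J.\tag{3.4}$$

1. *If $J\ne\varnothing$, then $M$ is not $J$-free.*
2. *If $Z$ is $J$-free, then $\hom^1(M,Z)\ge-(h,Z)$. If equality holds, then $Z$ is $J$-orthogonal.*

*Proof.* Throughout, $U$ denotes a subobject of $M$ lying in $\mathcal A_J$. We claim that for every nonzero linear form $\theta$ on $\mathbb R^J$, some $U$ satisfies $\theta([M/U]-h)>0$.

Choose $w\in W_J$ with $\theta(w\alpha_s)\ge0$ for all $s\in J$, and take $U$ from Lemma 3.2(2). Since $wh=h$,
$$[M/U]-h=w\bigl([H^0T_w^{-1}M]-h\bigr).$$
By (3.4), this is a combination of the $w\alpha_s$, $s\in J$, with all coefficients positive. The claim follows.

Apply the claim to $\theta(x)=-x_s$. It gives $U$ with $[M/U]_s<h_s<[M]_s$, so $S_s$ is a composition factor of $U$. This proves (1). It also shows that each $S_s$, $s\in J$, embeds in some $M/U$.

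For (2), the vanishing of $\operatorname{Hom}(U,Z)$ gives an injection $\operatorname{Hom}^1(M/U,Z)\to\operatorname{Hom}^1(M,Z)$. Put $\theta=-(\,\cdot\,,Z)|_{\mathbb R^J}$. By (3.1), for every $U$,
$$\hom^1(M,Z)+(h,Z)\ \ge\ \hom(Z,M/U)+\theta([M/U]-h).$$
If $\theta\ne0$, the claim makes the left side positive. If $\theta=0$, the left side is nonnegative.

Equality therefore forces $\theta=0$ and $\operatorname{Hom}(Z,M/U)=0$ for all $U$. Then $(\alpha_s,Z)$, $\hom(Z,S_s)$ and $\hom(S_s,Z)$ vanish for all $s\in J$. By duality and (3.1), $Z$ is $J$-orthogonal. ∎

**Proposition 3.6 (descent).** *Let $a\le0$ and let $X\in\mathcal D^{[a,0]}$ be spherical. Let $J\ne\varnothing$ be Dynkin and put $h=h_J[H^0X]$. Suppose that $(h,H^jX)\le0$ for all $j<0$, and that $X$ is not in the $B_J$-orbit of any $S_s$ with $s\in J$. Then there are $X'\in B_JX\cap\mathcal D^{[a,0]}$ and $s\in J$ with $[H^0X']_s\le h_s$.*

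*Proof.* Suppose not. By (2.2), neither $h$ nor the numbers $(h,H^jX)$ change when $X$ is replaced by another member of $B_JX\cap\mathcal D^{[a,0]}$.

We proceed through $j=a,a+1,\dots,0$, assuming at stage $j$ that $H^iX$ is $J$-orthogonal for all $i<j$. This holds trivially for $j=a$.

Every composite $\beta X\to S_s\to\beta X[j]$, with $\beta\in B_J$ and $s\in J$, vanishes. For $j<0$, this is because $\operatorname{Hom}^j(X,X)=0$. For $j=0$, a nonzero composite would be invertible and would force $\beta X\cong S_s$. Apply Lemma 3.3 with $Y=X[j]$. After replacing $X$ within $B_JX\cap\mathcal D^{[a,0]}$, we may assume that $H^jX$ is $J$-free, with the lower cohomology unchanged.

In particular, $H^aX$ is $J$-free. By Lemma 3.2(2), $T_w^{-1}X\in\mathcal D^{[a,0]}$ for every $w\in W_J$. Put $M=H^0X$. Since $H^0T_w^{-1}X=H^0T_w^{-1}M$, our supposition shows that $M$ satisfies (3.4).

If $j<0$, Lemmas 3.1 and 3.5(2) give
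$$0=\hom^1(M,H^jX)\ge-(h,H^jX)\ge0.$$
So $H^jX$ is $J$-orthogonal, and we pass to the next stage. At $j=0$ the object $M$ is $J$-free, contradicting Lemma 3.5(1). ∎

## 4. Spherical objects for $N=2$

**Proof of Theorem B for $N=2$.** Suppose there is a counterexample. Choose one of least cohomological width and shift it into $\mathcal D^{[a,0]}$, with $-a$ as small as possible.

Among all counterexamples $X\in\mathcal D^{[a,0]}$ and all Dynkin sets $J$, choose a pair minimising $c_J[H^0X]$. Put $h=h_J[H^0X]$. By Lemma 3.4(2), $(h,\alpha_s)\le0$ at every vertex.

If $J\ne\varnothing$, Proposition 3.6 and Lemma 3.4(3) produce a pair of smaller complexity. So $J=\varnothing$, $h=[H^0X]$ and $(h,h)\le0$. Lemma 3.1 gives $H^0X=0$, contradicting the choice of $a$. ∎

Let $L$ be a set of vertices. Consider a pair $(X,J)$ with $X\in\mathcal D^{\le0}$ and $J\subset L$ Dynkin. Its *height* is $h=h_J[H^0X]$. Call the pair *$L$-terminal* if

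- (T1) $(h,\alpha_s)\le0$ for all $s\in L$;
- (T2) $[H^0X']_s>h_s$ for all $s\in J$ and all $X'\in B_JX\cap\mathcal D^{\le0}$.

By Lemma 3.4, these conditions say that the complexity cannot be lowered by adding a vertex of $L$ to $J$, or by moving within $B_JX\cap\mathcal D^{\le0}$ and deleting a vertex of $J$.

**Lemma 4.1.** *Let $X\in\mathcal D_2(\widetilde Q)$ be framed and spherical. Suppose that $b\ge0$ and $(X[b],J)$ is $I$-terminal. Then $J=\varnothing$. If $b>0$, then $H^bX=0$. If $b=0$, then $X\cong S_o$.*

*Proof.* If $b>0$, then $h_o=0$, so $(h,\alpha_o)\le0$. If $b=0$, then $H^jX\in\mathcal A_I$ for $j<0$. In either case, (T1) gives $(h,H^jX)\le0$ for $j<b$. Proposition 3.6 and (T2) now force $J=\varnothing$. Thus $h=[M]$, where $M=H^bX$.

If $b>0$, then $(M,M)\le0$, so $M=0$ by Lemma 3.1. If $b=0$, write $[M]=\alpha_o+v$ with $v\in\mathbb N^I$. Then
$$2\le(M,M)\le(M,\alpha_o)=2-|v|,$$
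so $M=S_o$. For $j<0$, Lemma 3.1 and (3.1) give $0=\hom^1(S_o,H^jX)=|[H^jX]|$. Hence $X\cong S_o$. ∎

**Transitivity in Theorem C for $N=2$.** Fix an orbit of framed spherical objects. Let $b\ge0$ be least such that the orbit meets $\mathcal D^{\le b}$. Choose $X$ in this intersection and a Dynkin set $J\subset I$ minimising $c_J[H^bX]$. Then $(X[b],J)$ is $I$-terminal. By Lemma 4.1 and the minimality of $b$, we have $b=0$ and $X\cong S_o$. ∎

## 5. The stabiliser of the frame

This section follows the strategy of [O1, O2]. The first lemma uses the method of Brav and Thomas [BT].

**Lemma 5.1.** *Let $L$ be Dynkin and $y\notin L$. Let $K\subset L$ consist of the vertices not adjacent to $y$. If $\gamma\in B_L$ and $\gamma S_y\cong S_y$, then $\gamma\in B_K$.*

*Proof.* Let $p$ be a positive word in the generators of $B_L$. Call $(s,b)\in L\times\mathbb Z$ a *top* of $p$ if $pS_y\in\mathcal D^{\le b}$ and $\operatorname{Hom}(pS_y,S_s[-b])\ne0$. The empty word has no top.

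*Claim 1. If $(s,b)$ is a top of $p$, then $p$ can be rewritten by braid relations to begin with $\sigma_s$.*

Use induction on length, and suppose $p=\sigma_tq$ with $t\ne s$. By Lemma 3.2(1), $qS_y\in\mathcal D^{\le b}$ and $\operatorname{Hom}(qS_y,S_t[-b])=0$. Now $qS_y$ maps nontrivially to $T_t^{-1}S_s[-b]$, and $T_t^{-1}S_s$ is either $S_s$ or an extension of $S_s$ by $S_t$. So $(s,b)$ is a top of $q$, and we may write $q=\sigma_sr$.

If $s$ and $t$ are not adjacent, we are done. Otherwise $T_s^{-1}T_t^{-1}S_s\cong S_t$, so $(t,b)$ is a top of $r$. Then $p$ can be made to begin with $\sigma_t\sigma_s\sigma_t=\sigma_s\sigma_t\sigma_s$.

*Claim 2. If $p$ contains a letter outside $K$, then it has a top.*

If $pS_y\notin\mathcal D^{\le0}$, its highest cohomology lies in $\mathcal A_L$, and any simple quotient gives a top. Otherwise $pS_y\in\mathcal A$. Write $p=p_1\sigma_sp_2$, with $s\notin K$ and $p_2$ a word in $K$. There is a nonzero map $T_sS_y\to S_s$, hence a nonzero map $pS_y\to p_1S_s$. Since $p_1S_s\in\mathcal D_L\cap\mathcal D^{\ge0}$, the object $pS_y$ has a nonzero quotient in $\mathcal A_L$. This gives a top.

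Since $L$ is Dynkin, $\gamma=p^{-1}q$ for positive words $p,q$ [BS]. Choose them of least total length. As $pS_y\cong qS_y$, they have the same tops. By Claim 1 and minimality, they have none. By Claim 2, both are words in $K$. ∎

**Lemma 5.2.** *Let $L$ be Dynkin. Let $(X,J)$ and $(X',J')$ be $L$-terminal, with heights $h$ and $h'$. Suppose $X=\gamma X'$ with $\gamma\in B_L$. Then $h=h'$ and $\gamma\in B_K$, where $K=\{s\in L:(h,\alpha_s)=0\}$.*

*Proof.* Choose an integer $m>0$ such that $n_s=-m(h',\alpha_s)$ is an integer for all $s\in L$. These numbers are nonnegative and vanish on $J'$. Adjoin a new source $y$, with $n_s$ arrows to each $s\in L$ and no other arrows. Put $Y=\gamma S_y$.

The spectral sequence (3.2) for $(X',S_y)$ has only the column $p=1$. Therefore
$$\operatorname{Hom}^{\le0}(X,Y)=0,\qquad\hom^1(X,Y)=\sum_sn_s[H^0X']_s=\sum_sn_sh'_s.$$

We may replace $(X,Y,\gamma)$ by $(\beta X,\beta Y,\beta\gamma)$ whenever $\beta\in B_J$ and $\beta X\in\mathcal D^{\le0}$. This preserves terminality. It does not affect the conclusion, since $J\subset K$.

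Proceed upwards through the integers $j\le0$, starting below the cohomology of $Y$. Assume that $H^iY$ is $J$-orthogonal for $i<j$. By Lemma 3.3, we may assume that $H^jY$ is $J$-free. Condition (T2) implies (3.4) for $H^0X$. So (3.3) and Lemma 3.5 give
$$\hom^{j+1}(X,Y)\ge\hom^1(H^0X,H^jY)\ge-(h,H^jY).$$
If $j<0$, the left side is zero. The right side is nonnegative, since $H^jY\in\mathcal A_L$. So $H^jY$ is $J$-orthogonal and we continue.

At $j=0$, write $[H^0Y]=\alpha_y+v$ with $v\in\mathbb N^L$. Since $h-h'\in\mathbb R^L$, the inequality becomes
$$m(h',h-h')=\sum_sn_s(h'_s-h_s)\ge-(h,v)\ge0.\tag{5.1}$$
Exchanging the two pairs gives $(h,h'-h)\ge0$. Hence $(h-h',h-h')\le0$, and $h=h'$ because $L$ is Dynkin.

The neighbours of $y$ are now exactly the vertices of $L\setminus K$. By (5.1), $v$ is supported on $K$, so $S_y$ is a direct summand of $H^0Y$. Lemma 3.1 gives $\operatorname{Hom}^1(S_y,H^iY)=0$, and thus $H^iY\in\mathcal A_K$ for $i\ne0$. So the indecomposable object $Y$ lies in $\mathcal D_K\times\mathcal D_{\{y\}}$, and $Y\cong S_y$. Apply Lemma 5.1. ∎

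**Freeness in Theorem C for $N=2$.** Fix $b\ge0$. Call $\beta\in B_Q$ *admissible* if $X_\beta:=\beta S_o[b]$ lies in $\mathcal D^{\le0}$.

Define a graph $G_b$ whose vertices are the pairs $(J,B_J\beta)$, with $J\subset I$ Dynkin and $\beta$ admissible. For $s\in J$ and $\beta$ admissible, join $(J,B_J\beta)$ to $(J\setminus\{s\},B_{J\setminus\{s\}}\beta)$.

By (2.2), each vertex has a well-defined height $h_J[H^0X_\beta]$ and complexity. We say *lower* for "of smaller complexity". Adjacent vertices have different complexities. Call a vertex *bottom* if its height is $0$ (when $b>0$) or $\alpha_o$ (when $b=0$). Bottom vertices are lower than all others.

*Claim. If $v=(J,B_J\beta)$ is not bottom, any two lower neighbours of $v$ are joined by a path of vertices lower than $v$.*

Let $h$ be the height of $v$.

*Case 1: $(h,\alpha_s)>0$ for some $s\in I$.* Adding $s$ to $J$ gives a lower neighbour $u$. We join every other lower neighbour to $u$.

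If that neighbour is obtained by adding $t$, then $(h,\alpha_t)>0$. By Lemma 3.4(2), adding both $s$ and $t$ gives a lower vertex adjacent to both.

Otherwise the neighbour is $(J\setminus\{t\},B_{J\setminus\{t\}}\beta')$, where $\beta'\in B_J\beta$ is admissible and $[H^0X_{\beta'}]_t\le h_t$. Put $K=(J\cup\{s\})\setminus\{t\}$. The vertex $(K,B_K\beta')$ is adjacent to both; let $h''$ be its height. The vector $h-h''$ is nonnegative outside $K$. It pairs nonnegatively with each $\alpha_r$, $r\in K$, and positively with $\alpha_s$. By Lemma 3.4(1), $|h''|<|h|$.

*Case 2: $(h,\alpha_s)\le0$ for all $s\in I$.* Both neighbours lie in the subgraph of vertices $(J',B_{J'}\beta')$ with $J'\subset J$ and $\beta'\in B_J\beta$. Descend from each within this subgraph as far as possible. We reach vertices $(J_i,B_{J_i}\beta_i)$, $i=1,2$, for which $(X_{\beta_i},J_i)$ is $J$-terminal.

By Lemma 5.2, they have a common height $h'$, and $B_K\beta_1=B_K\beta_2$ for $K=\{s\in J:(h',\alpha_s)=0\}$. Adding the elements of $K$ one at a time joins both to $(K,B_K\beta_1)$ through vertices of height $h'$.

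If $K\ne J$, these vertices are lower than $v$, since $|h'|\le|h|$. If $K=J$, then $h'=h$ and $(X_{\beta_1},J_1)$ is $I$-terminal. Lemma 4.1 would then make $v$ bottom. This proves the claim.

Given a path between bottom vertices, repeatedly use the claim to remove a non-bottom vertex of greatest complexity. Each step lowers either the greatest complexity or its number of occurrences. By well-ordering, we obtain a path of bottom vertices with the same endpoints.

If $b>0$, such a path lies in $G_{b-1}$. Indeed, height zero means $H^0X_\beta\in\mathcal A_J$. For the longest element $w\in W_J$, Lemma 3.2(2) then gives $T_w^{-1}X_\beta\in\mathcal D^{\le-1}$. For an edge, apply this to the smaller coset.

Now suppose $\beta S_o\cong S_o$. The vertices $(\varnothing,\{1\})$ and $(\varnothing,\{\beta\})$ are bottom in every $G_b$. A word for $\beta$ joins them in $G_b$ for large $b$. By descending induction, they are joined by a path of bottom vertices in $G_0$. Every such vertex has $J=\varnothing$, since $(\alpha_o,\alpha_s)=-1$ for $s\in I$. No two of them are adjacent, so $\beta=1$. ∎

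## 6. From dimension two to dimension $N$

Let $N\ge3$. Give $A_N$ a second grading, by *weight*, in which $e_i$ and $a$ have weight $0$, and $a^*$ and $\omega_i$ have weight $1$. This is the double grading of [IQ]. The next lemma is an instance of the principle that rigid objects are gradable; compare [KMV].

**Lemma 6.1.** *If $X\in\mathcal D_N(Q)$ and $\operatorname{Hom}^1(X,X)=0$, then $X$ is represented by a weight-graded twisted complex whose differential has weight zero.*

*Proof.* Take a minimal twisted complex $(E,d)$ for $X$. Let $\mathcal Z$ be the scheme of square-zero $A$-linear endomorphisms of $E$ of degree one. The smooth connected group $G$ of degree-zero automorphisms of the graded module $E$ acts on $\mathcal Z$ by conjugation.

The tangent space at $d$ consists of the degree-one cocycles of $\operatorname{End}_A(E)$. The differential of the orbit map has the coboundaries as its image. These spaces coincide by hypothesis, so $Gd$ is open.

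Scaling by weight gives an action of $\mathbb G_m$ on $A$. Fixing the chosen generators extends it to a semilinear action on $E$. Thus $\widehat G=G\rtimes\mathbb G_m$ acts on $E$ and on $\mathcal Z$. The irreducible set $\widehat Gd$ is a union of open $G$-orbits, so it equals $Gd$.

Hence the stabiliser of $d$ in $\widehat G$ surjects onto $\mathbb G_m$, and so does a maximal torus of the reduced stabiliser. Choose a cocharacter of this torus lying over $z\mapsto z^m$, with $m>0$. It gives a decomposition $E=\bigoplus E_r$, compatible with degree and preserved by $d$. Elements of weight one raise $r$ by $m$. Give $E_r$ weight $\lfloor r/m\rfloor$.

Finally, choose generators homogeneous for both gradings. We still have $dE\subset EA^{>0}$. Since $N\ge3$, the space $A^1$ is spanned by the arrows of the acyclic quiver $Q$. Ordering the generators first by degree and then along $Q$ makes $d$ triangular. ∎

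A weight-graded dg $A_N$-module $X$ gives a weight-graded dg $A_2$-module $X^{(2)}$ as follows. Keep the space, the weights and the differential. For $x$ of degree $p$ and weight $m$, take the new degree to be $p-(N-2)m$, and set
$$x\cdot a=(-1)^{Nm}xa,\qquad x\cdot a^*=xa^*,\qquad x\cdot\omega_i=(-1)^{Nm}x\omega_i.$$
Then $(x\cdot a)\cdot a^*=x\cdot\omega_i$ and $(x\cdot a^*)\cdot a=-x\cdot\omega_j$, as required.

This is an isomorphism of the dg categories of weight-graded modules. It sends $e_iA_N$ to $e_iA_2$ up to isomorphism. It commutes with the weight shift up to a cohomological shift; for odd $N$, the comparison map is multiplication by $(-1)^p$.

Consequently it preserves the total dimension of $\operatorname{Hom}^\bullet$, summed over weights. It also commutes with the evaluation and coevaluation cones defining $T_i^{\pm1}$. Together with (2.1), this gives
$$\dim\operatorname{Hom}^\bullet(X,X)=\dim\operatorname{Hom}^\bullet(X^{(2)},X^{(2)}),\qquad m_i(\beta X)=m_i(\beta X^{(2)})\tag{6.1}$$
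for every weight-graded twisted complex $X$ and every $\beta\in B_Q$.

**Proof of Theorems B and C for $N\ge3$.** Let $X$ be spherical, and grade it by Lemma 6.1. By (6.1) and Calabi–Yau duality, $X^{(2)}$ is spherical. An object is a shift of $S_i$ exactly when its numbers $m_j$ equal $\delta_{ij}$. So Theorem B follows from (6.1) and the case $N=2$.

Now work over $\widetilde Q$. If $X$ is framed, then $m_o(X^{(2)})=1$, so a shift of $X^{(2)}$ is framed. Hence some $\beta\in B_Q$ takes $X^{(2)}$, and therefore $X$, to a shift of $S_o$. Since $\beta X$ is framed, $\beta X\cong S_o$.

Similarly, if $\beta S_o\cong S_o$ in dimension $N$, then (6.1) and (2.2) give the same in dimension two. So $\beta=1$. ∎

## 7. Finite hearts

Let $N\ge3$, and let $\pi:\operatorname{per}\Gamma\to\mathcal C=\operatorname{per}\Gamma/\mathcal D$ be the quotient to the cluster category. An object $P$ is *silting* if it generates $\operatorname{per}\Gamma$ and $\operatorname{Hom}^{>0}(P,P)=0$. We take silting objects to be basic. We use four known results, each valid for every acyclic quiver.

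**(F1) Silting objects and hearts** (Keller–Nicolás; see [KY, F]). Silting objects $P=\bigoplus P_i$ correspond bijectively to finite hearts, by
$$\mathcal H_P=\{X\in\mathcal D:\operatorname{Hom}^p(P,X)=0\text{ for }p\ne0\}.$$
The simples $X_j$ of $\mathcal H_P$ satisfy $\hom^p(P_i,X_j)=\delta_{ij}\delta_{p0}$. A perfect object $R$ lies in $\operatorname{add}P$ if $\operatorname{Hom}^p(R,X_j)=0$ for all $j$ and all $p\ne0$. Irreducible mutations correspond to simple tilts. The bijection respects the partial orders, so $\mathcal H_P\subset\mathcal D^{[2-N,0]}$ if and only if $P$ lies in
$$\mathcal F=\operatorname{add}\Gamma*\operatorname{add}\Gamma[1]*\dots*\operatorname{add}\Gamma[N-2].$$

**(F2) The cluster category** ([G], [IY, §5]). The functor $\pi$ restricts to an equivalence $\mathcal F\to\mathcal C$. For every silting object $P$, the object $\pi P$ is cluster tilting, and $\operatorname{Hom}^p(P,P)\to\operatorname{Hom}^p(\pi P,\pi P)$ is bijective for $p\le0$.

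**(F3) Reachable hearts** [KQ, §8]. Reachable hearts are finite and have spherical simples. The group $\mathrm{Br}$ preserves $\mathrm{EG}^\circ$, and $\mathcal H_P\mapsto\pi P$ induces $\mathrm{EG}^\circ/\mathrm{Br}\cong\mathrm{CEG}_{N-1}(Q)$. Every cluster tilting object comes from a reachable heart contained in $\mathcal D^{[2-N,0]}$.

**(F4) Silting reduction** ([K1, §7], [IY, Theorem 3.7]). Put $\widetilde\Gamma=\Gamma_N\widetilde Q$ and $P_o=e_o\widetilde\Gamma$. The functor $F=-\otimes^{\mathbf L}_{\widetilde\Gamma}\Gamma$ identifies $\operatorname{per}\Gamma$ with $\operatorname{per}\widetilde\Gamma/\operatorname{thick}P_o$. It induces a bijection from the silting objects having $P_o$ as a summand to the silting objects of $\operatorname{per}\Gamma$, matching the remaining indecomposable summands.

We first show that Theorem C applies to simples of hearts not yet known to be reachable. Compare the use of cluster equivalences in [HI].

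**Lemma 7.1.** *The simples of every finite heart are spherical.*

*Proof.* Let the heart be $\mathcal H_P$. By (F2) and (F3), there is a reachable heart $\mathcal H_{P'}$ with $\pi P'\cong\pi P$. Enhance $\mathcal C$ by the dg quotient. By (F2) and the silting condition, we have quasi-isomorphic dg algebras
$$\operatorname{REnd}(P)\simeq\tau_{\le0}\operatorname{REnd}_{\mathcal C}(\pi P)\simeq\tau_{\le0}\operatorname{REnd}_{\mathcal C}(\pi P')\simeq\operatorname{REnd}(P').$$
Both $P$ and $P'$ are compact generators. Derived Morita theory therefore gives an autoequivalence of the derived category of $\Gamma$ taking $P'$ to $P$. It preserves $\mathcal D$ and takes $\mathcal H_{P'}$ to $\mathcal H_P$. The simples of $\mathcal H_{P'}$ are spherical by (F3). ∎

**Proposition 7.2.** *Let $\mathcal H$ be a finite heart of $\mathcal D_N(Q)$, with simples $X_1,\dots,X_n$. Up to isomorphism, there is a unique framed object $\Phi(\mathcal H)$ such that $\Phi(\mathcal H),X_1,\dots,X_n$ are the simples of a finite heart of $\mathcal D_N(\widetilde Q)$. It is spherical, and $\Phi(\beta\mathcal H)\cong\beta\Phi(\mathcal H)$ for all $\beta\in B_Q$.*

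*Proof.* Write $\mathcal H=\mathcal H_P$, and lift $P$ by (F4) to $\widetilde P=P_o\oplus\bigoplus\widetilde P_i$. By adjunction,
$$\operatorname{Hom}^\bullet(\widetilde P_i,X_j)=\operatorname{Hom}^\bullet(P_i,X_j),\qquad\operatorname{Hom}^\bullet(P_o,X_j)=0.$$
So the $X_j$ are the simples of $\mathcal H_{\widetilde P}$ dual to the $\widetilde P_j$. The remaining simple is dual to $P_o$. It is framed, because $\hom^p(P_o,X)=[H^pX]_o$ for every $X$.

Conversely, suppose that the simples of $\mathcal H_{\widetilde P'}$ are the $X_j$ and one framed object. By (F1), $P_o$ is a summand of $\widetilde P'$. By adjunction, the heart of the silting object $F\widetilde P'$ contains every $X_j$. It therefore contains $\mathcal H$, and so equals $\mathcal H$. By (F1) and (F4), $\widetilde P'\cong\widetilde P$. This proves uniqueness.

Sphericity is Lemma 7.1 for $\widetilde Q$. Equivariance follows from uniqueness, since $B_Q$ preserves framed objects by (2.2). ∎

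**Lemma 7.3.** *If $\Phi(\mathcal H)\cong S_o$, then $\mathcal H\subset\mathcal D^{[2-N,0]}$ and $\mathcal H$ is reachable.*

*Proof.* For $M\in\mathcal A_I$, the space $\operatorname{Hom}^\bullet(S_o,M)$ is concentrated in degree $N-1$ and has dimension $|[M]|$. The spectral sequence (3.2), which exists for every $N$, therefore gives
$$\hom^{j+N-1}(S_o,X)=|[H^jX]|\qquad(X\in\mathcal D_N(Q)).$$

Let $X$ be a simple of $\mathcal H$. Then $S_o$ and $X$ are distinct simples of a common heart. So $\operatorname{Hom}^p(S_o,X)$ vanishes for $p\le0$, and by Calabi–Yau duality also for $p\ge N$. Hence $H^jX=0$ unless $2-N\le j\le0$.

Thus $\mathcal H=\mathcal H_P$ with $P\in\mathcal F$. By (F3), there is a reachable heart $\mathcal H_{P'}$ with $P'\in\mathcal F$ and $\pi P'\cong\pi P$. By (F2), $P\cong P'$. ∎

**Proof of Theorem A.** Let $\mathcal H$ be a finite heart. By Proposition 7.2 and Theorem C, $\Phi(\mathcal H)\cong\beta S_o$ for some $\beta\in B_Q$. Then $\Phi(\beta^{-1}\mathcal H)\cong S_o$, so $\beta^{-1}\mathcal H$ is reachable by Lemma 7.3. By (F3), so is $\mathcal H$. Hence $\mathrm{EG}^{\rm fin}=\mathrm{EG}^\circ$.

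If $\gamma\mathcal H=\mathcal H$, then $\gamma\Phi(\mathcal H)\cong\Phi(\mathcal H)$, so $\gamma=1$ by Theorem C. Thus $B_Q$ acts freely, and $B_Q\to\mathrm{Br}$ is an isomorphism. The description of the quotient now follows from (F3). ∎

**Corollary 7.4.** *Let $Q$ be acyclic and $N\ge3$.*

1. *Any two silting objects of $\operatorname{per}\Gamma_NQ$ are connected by irreducible mutations.*
2. *The group $B_Q$ acts simply transitively on the silting objects lying over any given cluster tilting object.*
3. *The Ext quiver of every finite heart is the augmented Buan–Thomas coloured quiver of its cluster tilting object.*

*Proof.* Parts (1) and (2) restate Theorem A through (F1). Part (3) is proved for reachable hearts in [KQ, §8], so it follows from Theorem A(1). ∎
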